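\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}

\title{Milnor--Wood inequalities, the sign of the Euler characteristic, and affine doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Generalized Chern Conjecture is equivalent to a signed Milnor--Wood inequality, and that it implies the Hopf--Thurston sign conjecture for manifolds with stably flat tangent bundle. We also show that every closed orientable $3$-manifold contains a hyperbolic link whose exterior has an affine double. In particular, closed affine manifolds can have positive simplicial volume, even with metabelian holonomy.
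\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented $n$-manifold. All manifolds in this paper are smooth and connected. For an oriented $\R^n$-bundle $\xi$ over $M$, write $\chi(\xi)$ for its Euler number. A bundle is \emph{flat} if it comes from a representation of $\pi_1(M)$, and \emph{stably tangent} if it is stably isomorphic to $TM$. Following Bucher and Gelander \cite{BG12}, let $MW(M)\in[0,\infty]$ be the least constant such that
\[
|\chi(\xi)|\le MW(M)\cdot|\chi(M)|
\]
for all flat oriented $\R^n$-bundles $\xi$.

Milnor \cite{Mi} proved that an oriented plane bundle over a surface of genus $g\ge1$ has a flat structure exactly when $|\chi(\xi)|\le g-1$. Bucher and Gelander extended the inequality to local products of surfaces \cite{BG11} and proved that $MW$ is multiplicative \cite{BG12}.

These inequalities are aimed at Chern's conjecture that closed affine manifolds have zero Euler characteristic. It is known for surfaces \cite{Be}, for complete structures \cite{KS}, and in the presence of a parallel volume form \cite{Kl}. Two conjectures connect it with Milnor--Wood inequalities, and we prove one theorem about each.

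\begin{conjecture}[Generalized Chern Conjecture]\label{gcc}
A closed oriented aspherical manifold with flat tangent bundle has zero Euler characteristic.
\end{conjecture}

Asphericity is necessary by Smillie's examples \cite{Sm}. Milnor observed that $MW(M)<1$ implies the conjecture for $M$. We show that an inequality of this kind is also necessary, and that it must carry a sign.

\begin{thm}\label{thm:sign}
The following statements are equivalent.
\begin{enumerate}
\item The Generalized Chern Conjecture holds in all dimensions.
\item Let $M$ be a closed oriented aspherical $2m$-manifold, $m\ge1$, and let $\xi$ be a flat oriented stably tangent bundle over $M$, of any rank. Then
\[
(-1)^m\chi(M)\ge0 .
\]
If moreover $\xi$ has rank $2m$ and $\chi(\xi)\ne0$, then $(-1)^m\chi(M)>|\chi(\xi)|$.
\end{enumerate}
\end{thm}

The inequality $(-1)^m\chi(M)\ge0$ for closed aspherical $2m$-manifolds is the Hopf--Thurston Conjecture. Thus Conjecture \ref{gcc} contains that conjecture for all stably parallelizable manifolds.

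Bucher and Gelander asked whether $MW$ is bounded on the closed aspherical manifolds of each dimension, and whether $\chi(M)=0$ forces $\chi(\xi)=0$ for flat bundles over aspherical $M$ \cite[Questions 1 and 3]{BG12}. For these questions no hypothesis on the tangent bundle is needed.

\begin{cor}\label{cor:questions}
Suppose that some closed aspherical $2m$-manifold $M$ has $(-1)^m\chi(M)<0$. Then some closed aspherical $(2m+2)$-manifold of zero Euler characteristic carries a flat bundle of nonzero Euler number. Hence a positive answer to either question in dimension $2m+2$ implies the Hopf--Thurston Conjecture in dimension $2m$.
\end{cor}

The second conjecture is due to Bucher, Connell and Lafont \cite{BCL}. It would imply Chern's conjecture, because Euler numbers of flat bundles satisfy $|\chi(\xi)|\le2^{-n}\|M\|$, where $\|M\|$ is the simplicial volume (Smillie, Ivanov--Turaev \cite{IT}).

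\begin{conjecture}\label{bcl}
Every closed affine manifold has zero simplicial volume.
\end{conjecture}

\begin{thm}\label{thm:affine}
Every closed orientable $3$-manifold contains a hyperbolic link such that the double of its exterior admits an affine structure. The holonomy can be taken in the metabelian group $\Aff(\R)\times\Aff(\R)\times\Aff(\R)$.
\end{thm}

\begin{cor}\label{cor:volume}
Conjecture \ref{bcl} fails for aspherical manifolds in every dimension $3k$, $k\ge1$. Moreover, every closed oriented $3$-manifold is the target of a degree one map from a closed affine $3$-manifold.
\end{cor}

\begin{rem}
1. Neither Chern's conjecture nor Conjecture \ref{gcc} is decided here. Theorem \ref{thm:sign} is an equivalence, and the manifolds of Corollary \ref{cor:volume} have zero Euler characteristic.

2. Conjecture \ref{bcl} is proved in \cite{BCL} for aspherical manifolds whose holonomy is injective and contains a nontrivial translation. The example of Section \ref{sec:affine} shows that injectivity cannot be dropped.

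3. The proof of Theorem \ref{thm:sign} follows Smillie's idea \cite{Sm} of correcting the Euler characteristic until it equals the Euler number of a flat bundle. Davis's reflection trick \cite{Da83} and an amalgam of products replace his connected sums. In Theorem \ref{thm:affine} we deform a structure until its torus ends become totally geodesic, and then double. Ballas, Danciger and Lee \cite{BDL} did this for convex projective structures, starting from a hyperbolic metric. We start from the Euclidean $3$-torus.
\end{rem}

The following questions are left open by these methods.
\begin{enumerate}
\item Does Conjecture \ref{gcc} imply the Hopf--Thurston Conjecture for manifolds with nonzero rational Pontryagin classes?
\item Is there a closed affine manifold of positive simplicial volume in dimension $4$ or $5$?
\end{enumerate}

\section{Amalgams of products}

\begin{lem}\label{lem:Z}
Let $M$ and $Q$ be closed oriented aspherical $n$-manifolds, $n\ge 2$, with flat oriented $\R^n$-bundles $\xi$ and $\zeta$. There are an even integer $r>0$, a compact orientable aspherical $(n+1)$-manifold $Z$ and a flat oriented $\R^n$-bundle $\beta$ over $Z$ such that:
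\begin{itemize}
\item $\partial Z$ consists of $r$ copies of $M$ and $r$ copies of $Q$, all $\pi_1$-injective, on which $\beta$ restricts to $\xi$ and $\zeta$;
\item if $\xi$ and $\zeta$ are stably tangent, then so is $\beta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $N$ be the boundary connected sum of $M\times[0,1]$ and $Q\times[0,1]$ along $M\times\{1\}$ and $Q\times\{1\}$. It is orientable and homotopy equivalent to $M\vee Q$, hence aspherical. Its boundary consists of $M$, $Q$ and a third component $Y$. The bundles $\xi$ and $\zeta$ define a flat oriented bundle $\beta_0$ over $N$. A stable bundle over a wedge is determined by its two restrictions, so $\beta_0$ is stably tangent if $\xi$ and $\zeta$ are.

Choose a smooth flag triangulation of $Y$ with vertex set $S$, and let $Y_s$ be the cell dual to $s\in S$. These cells make $N$ a smooth manifold with corners \cite[\S17]{Da83}. Put
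\[
Z=\big(N\times(\Z/2)^S\big)/\!\sim,\qquad (p,g)\sim(p,gs)\ \text{ for }p\in Y_s .
\]
Davis's theorem states that this space is aspherical whenever $N$ is aspherical and the triangulation is flag \cite[\S15]{Da83}, \cite[\S11.1]{Da08}. Let $f:Z\to N$ be the projection, $r=2^{|S|}$ and $\beta=f^*\beta_0$. Each boundary component of $Z$ is mapped by $f$ homeomorphically onto $M$ or $Q$. These are $\pi_1$-injective in $N$, which gives the first assertion.

Choose defining functions $u_s\ge0$ for the faces $Y_s$. Extend them to a slight thickening $N^+$ of $N$ along $Y$, so that $N=\{u_s\ge0\text{ for all }s\}$. Then
\[
Z=\{(p,t)\in N^+\times\R^S: t_s^2=u_s(p)\text{ for all }s\}.
\]
This is a regular level set, because at each point the differentials of the vanishing $u_s$ are independent. Hence $TZ$ is stably isomorphic to $f^*TN$. This gives orientability and the second assertion.
\end{proof}

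\begin{prop}\label{prop:X}
Keep the notation of Lemma \ref{lem:Z}, with $n$ even. Let $a,b,d$ be even integers with $a\ge r$ and $b\ge r+2|d|$. There are a closed oriented aspherical $(n+2)$-manifold $X$ and a flat oriented $\R^{n+2}$-bundle $\omega$ over $X$ such that
\[
\chi(X)=-a\,\chi(M)-b\,\chi(Q),\qquad \chi(\omega)=d\,\chi(\zeta).
\]
If $\xi$ and $\zeta$ are stably tangent, then so is $\omega$.
\end{prop}

\begin{proof}
To each component $C$ of $\partial Z$ assign a compact orientable surface $P_C$ with one boundary circle. For one copy of $M$ take genus $1+(a-r)/2$. For one copy $C_0$ of $Q$ take genus $h=1+(b-r)/2$. For all other components take genus $1$. Put
\[
X=(Z\times S^1)\ \cup\ \bigcup_C\,(C\times P_C).
\]
The pieces are aspherical, and they are glued along the aspherical manifolds $C\times S^1$, which are $\pi_1$-injective on both sides. So $X$ is aspherical, and
\[
\chi(X)=\sum_C\chi(C)\chi(P_C)=-a\,\chi(M)-b\,\chi(Q).
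\]

Let $Z^+=Z\cup(\partial Z\times[0,\infty))$. Embed each $P_C$ in $[0,\infty)\times\R^2$ so that near its boundary it is the cylinder over the unit circle. This embeds $X$ in $Z^+\times\R^2$ as a hypersurface bounding a compact region. Thus $X$ is orientable, and $TX$ is stably isomorphic to $\pi^*TZ$, where $\pi:X\to Z$ is the projection.

Define $\kappa:X\to P_{C_0}/\partial P_{C_0}$ to be the projection on $C_0\times P_{C_0}$ and constant elsewhere. Its target is a closed surface of genus $h$, and $|d|\le h-1$. By Milnor's theorem this surface has a flat oriented plane bundle $\eta$ with Euler number $d$. Since $d$ is even, $\eta$ is stably trivial. Put
\[
\omega=\pi^*\beta\oplus\kappa^*\eta .
\]
This bundle is flat, and it is stably tangent if $\beta$ is. Its Euler class is the product of those of $\pi^*\beta$ and $\kappa^*\eta$, and the second factor is supported in $C_0\times P_{C_0}$. So $\chi(\omega)=d\,\chi(\zeta)$ for a suitable orientation of $X$.
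\end{proof}

\section{The signed Milnor--Wood inequality -- A proof of Theorem \ref{thm:sign}}

Statement (2) applied to $\xi=TM$ gives (1) in even dimensions. In odd dimensions there is nothing to prove.

Conversely, suppose that $(M,\xi)$ violates (2). By Lemma \ref{lem:destab}, it suffices to find a closed oriented aspherical manifold $X$ of even dimension and a flat stably tangent bundle $\omega$ of rank $\dim X$ with
\[
\chi(\omega)=\chi(X)\ne0 .
\]
Let $\Sigma$ be the surface of genus $3$, and let $\eta$ be a flat plane bundle over it with Euler number $2$. Both $T\Sigma$ and $\eta$ are stably trivial. Hence the product bundle $\eta^k$ over $\Sigma^k$ is stably tangent, with
\[
\chi(\Sigma^k)=(-4)^k,\qquad\chi(\eta^k)=2^k .
\]
One of the following three cases occurs.

\smallskip
\emph{Case 1: $(-1)^m\chi(M)<0$.} Multiplication by $\Sigma$ preserves this condition. After multiplying by a power of $\Sigma$ and adding trivial summands to $\xi$, we may assume that $\xi$ has rank $2m$. Apply Proposition \ref{prop:X} with $(Q,\zeta)=(\Sigma^m,\eta^m)$ and
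\[
a=2t|\chi(Q)|+2\chi(\zeta),\qquad b=2t|\chi(M)|,\qquad d=-2\chi(M),
\]
where $t$ is a large integer. Since $\chi(M)$ and $\chi(Q)$ have opposite signs, the terms in $t$ cancel. Thus $\chi(X)=-2\chi(\zeta)\chi(M)=\chi(\omega)\ne0$.

\smallskip
\emph{Case 2: $\xi$ has rank $2m$, $\chi(M)=0$ and $\chi(\xi)\neq0$.} Orient $\xi$ so that $\chi(\xi)>0$. Apply Proposition \ref{prop:X} with $(\Sigma^m,\eta^m)$ as the first pair and $(M,\xi)$ as the second. Take $a=r\chi(\xi)$, $d=-r\chi(\Sigma^m)$, and $b$ large and even. Then $\chi(X)=-r\chi(\xi)\chi(\Sigma^m)=\chi(\omega)\ne0$.

\smallskip
\emph{Case 3: $\xi$ has rank $2m$ and $0<|\chi(M)|\le|\chi(\xi)|$.} If equality holds, take $X=M\times M$ and $\omega=\xi\times\xi$. Otherwise replace $(M,\xi)$ by a high even power, so that $\chi(\xi)\ge2\chi(M)>0$. The surface $\Sigma'$ of genus $\chi(\xi)+1$ then has a flat plane bundle $\eta'$ with Euler number $-2\chi(M)$, and $\eta'$ is stably trivial. For $X=M\times\Sigma'$ and $\omega=\xi\times\eta'$ we get $\chi(X)=-2\chi(M)\chi(\xi)=\chi(\omega)\neq0$. \qed

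\begin{proof}[Proof of Corollary \ref{cor:questions}]
Passing to a double cover, we may assume that $M$ is oriented. Apply Proposition \ref{prop:X} with $\xi$ trivial, $(Q,\zeta)=(\Sigma^m,\eta^m)$, $a=2t|\chi(Q)|$, $b=2t|\chi(M)|$ and $d=2$, for $t$ large. Then $\chi(X)=0$ and $\chi(\omega)\ne0$. In particular $MW(X)=\infty$.
\end{proof}

\section{Affine structures on doubles -- A proof of Theorem \ref{thm:affine}}\label{sec:affine}

Let $T^3=\R^3/4\Z^3$, with coordinates $x_1,x_2,x_3$ indexed modulo $3$. Consider the six circles, or \emph{rods},
\[
R_i^\varepsilon=\{x_{i+1}=2\varepsilon,\ x_{i+2}=2\varepsilon+1\},\qquad i=1,2,3,\quad\varepsilon=0,1 .
\]
Any two are at distance at least $1$. Let $W$ be the complement of the open tubes of radius $1/4$ around them. The \emph{longitude} of $R_i^\varepsilon$ is a straight parallel curve on the boundary of its tube, oriented by $x_i$. Let $D_0:\widetilde W\to\R^3$ be the developing map of the Euclidean structure.

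A rod complement in $T^3$ is hyperbolic if three of the rods are linearly independent and no rod can be translated onto a parallel one in the complement of the others \cite[Theorem 3.1]{Hui}. To move $R_i^0$ to $R_i^1$ one must pass an odd value of $x_{i+1}$, where the moving rod meets $R_{i-1}^0$ or $R_{i-1}^1$. So the interior of $W$ is hyperbolic of finite volume. Theorem \ref{thm:affine} reduces to the following case.

\begin{thm}\label{thm:W}
The double of $W$ has an affine structure with holonomy in $\Aff(\R)^3$.
\end{thm}

Indeed, the exterior of $R_1^0\cup R_2^0\cup R_3^0$ in $T^3$ is the exterior of the Borromean rings (see \cite{HP}). Hence $W$ is the exterior of a link $L\subset S^3$ containing the Borromean rings. Every closed orientable $3$-manifold is a covering of $S^3$ branched along the Borromean rings \cite{HLM}. The exterior of the preimage of $L$ is then a finite cover of $W$. It is hyperbolic, and its double covers the double of $W$.

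\begin{proof}[Proof of Theorem \ref{thm:W}]
\emph{The holonomy.} Cyclic permutations of the coordinates preserve $W$ and the labels $\varepsilon$. So Proposition \ref{prop:rep} deforms the holonomy of each coordinate $x_i$ separately. Use the parameters $(\alpha,\beta)=(-2,1),(1,-2),(1,1)$ for $i=1,2,3$ respectively. We obtain a family
\[
\rho_t:\pi_1(W)\to\Aff^+(\R)^3
\]
in which $\rho_0$ is the holonomy of $D_0$. Up to $O(t^2)$, the logarithms of the three multipliers of the longitudes are
\[
t(-1,1,1)\ \text{ for }R_1^0,\qquad t(1,-1,1)\ \text{ for }R_2^0,\qquad t(-2,-2,2)\ \text{ for }R_3^0 .
\]
For the rods $R_i^1$ they are the negatives of these. In each case the multiplier along the rod and the two normal multipliers lie on opposite sides of $1$.

Fix a boundary torus and a lift of it to $\widetilde W$. Let $\mu$ and $\lambda$ be its meridian and longitude, reversing $\lambda$ if necessary so that it expands the normal directions for small $t>0$. After translating, permuting and changing signs of the coordinates, write them as $(s,w)\in\R\times\R^2$, so that the lifted rod is $\{w=0\}$ and $\rho_0(\lambda)$ is the translation $s\mapsto s+4$. For some $c\in\{1,2\}$, the multipliers of $\rho_t(\lambda)$ are
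\[
e^{-ct+O(t^2)}\ \text{ on }s,\qquad e^{ct+O(t^2)}\ \text{ on both coordinates of }w .
\]
For small $t>0$, therefore, $\rho_t(\lambda)$ has a unique fixed point $(s_t,w_t)$. It is also fixed by the commuting element $\rho_t(\mu)$. By Proposition \ref{prop:rep}(2), $w_t\to0$. The $s$-component of $\rho_t(\lambda)$ is a contraction converging to $s\mapsto s+4$, so $s_t\to+\infty$.

\smallskip
\emph{The developing map near the boundary.} The exponential map of $\Aff^+(\R)$ is a diffeomorphism. Put
\[
L_t=\tfrac14\log\rho_t(\lambda),\qquad K_t=\tfrac1{2\pi}\log\rho_t(\mu).
\]
These affine vector fields have diagonal linear parts and vanish at $(s_t,w_t)$, so they commute. As $t\to0$, we have $L_t\to\partial_s$ and $K_t\to0$.

On the universal cover of the collar $\frac14\le|w|\le\frac13$ use cylindrical coordinates $(s,R,\varphi)$, with $\mu$ acting by $\varphi\mapsto\varphi+2\pi$. Write $\nu=(\cos\varphi,\sin\varphi)$ and $\nu'=(-\sin\varphi,\cos\varphi)$, and define
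\[
D_t(s,R,\varphi)=\exp(sL_t+\varphi K_t)(P),\qquad P=(0,\,w_t+R\nu).
\]
This map is equivariant for $\rho_t(\lambda)$ and $\rho_t(\mu)$, and it converges smoothly to $D_0$ on compact sets. Its image lies in the half-space $\{s<s_t\}$, since this half-space contains $P$ and is preserved by both flows.

We claim that $D_t^*\partial_s$ points strictly out of $W$ along $R=\frac14$ for small $t>0$. The linear part of $\exp(sL_t+\varphi K_t)$ multiplies $\partial_s$ by a positive number. So $D_t^*\partial_s$ is a positive multiple of $v_1\partial_s+v_2\partial_\varphi+v_3\partial_R$, where
\[
v_1L_t(P)+v_2\big(K_t(P)+(0,R\nu')\big)+v_3(0,\nu)=(1,0).
\]
As $t\to0$, the solution $(v_1,v_2,v_3)$ tends to $(1,0,0)$ uniformly in $\varphi$. The $w$-components of $L_t(P)$ and $K_t(P)$ are $RA_t\nu$ and $RB_t\nu$, where $A_t=\frac{ct}4\,\mathrm{Id}+O(t^2)$ and $B_t\to0$. The component of the equation along $\nu'$ gives $v_2=O(t^2)$. The component along $\nu$ then gives
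\[
v_3=-\tfrac{cR}{4}\,t\,(1+o(1))<0 .
\]
This proves the claim.

\smallskip
\emph{Extension and doubling.} We extend $D_t$ by the usual proof of the Ehresmann--Thurston principle \cite{Th}. Cover $W$ by the six collars and finitely many balls disjoint from $\partial W$. On the preimage of a collar, extend the map above $\rho_t$-equivariantly. On the preimage of a ball, take $D_0$ on one lift and extend it $\rho_t$-equivariantly. Average these maps using a fixed partition of unity on $W$.

The average $D_t:\widetilde W\to\R^3$ is equivariant because $\rho_t$ acts by affine maps. It agrees with the previous formula near the boundary, and it converges to $D_0$ in the $C^1$ topology on a compact fundamental domain. So it is a local diffeomorphism for small $t>0$.

At each boundary torus, the hypotheses of Lemma \ref{lem:mirror} hold in the coordinates $(s-s_t,w)$. The reflections that occur belong to $\Aff(\R)^3$. That lemma gives the theorem.
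\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
The double $M$ of $W$ is orientable and aspherical. Simplicial volume is additive under gluing along incompressible tori, and it is a positive multiple of the volume on hyperbolic pieces \cite{Gr,So}. So $\|M\|>0$. The power $M^k$ is affine and aspherical, and $\|M^k\|\ge\|M\|^k$ \cite{Gr}.

A closed oriented $3$-manifold of positive simplicial volume has, for every closed oriented $3$-manifold $N$, a finite cover mapping to $N$ with degree one \cite[Theorem 1.2]{Sun}. Finite covers of $M$ are affine, which gives the second statement.
\end{proof}

The holonomy of $M$ contains a nontrivial translation. Indeed, every commutator in $\Aff(\R)^3$ is a translation, and the longitudes of $R_1^0$ and $R_3^0$ used below act on $x_2$ as dilations with different fixed points.

\section{Example: a deformation of one coordinate on the rod complement}

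Write $(x,y,z)=(x_1,x_2,x_3)$ and call $y$ the height.

\begin{prop}\label{prop:rep}
For all $\alpha,\beta\in\R$ there is a smooth family of homomorphisms $\rho_t:\pi_1(W)\to\Aff^+(\R)$, with $\rho_0$ the holonomy of $y\circ D_0$, such that:
\begin{enumerate}
\item up to $O(t^2)$, the logarithms of the multipliers of the longitudes of $R_1^0,R_2^0,R_3^0$ are $t\alpha,\ t(\alpha+\beta),\ t\beta$, and those of $R_1^1,R_2^1,R_3^1$ are their negatives;
\item the longitude of a lift of a horizontal rod at height $k$ fixes a point which depends continuously on $t$ and equals $k$ at $t=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Two subdivided lines.} Put $p=t(\alpha+\beta/2)$ and $q=t(\alpha-\beta)/2$, and define
\[
\ell_{2j}=e^{jq},\qquad\ell_{2j+1}=e^{p+jq}\qquad(j\in\Z).
\]
Define points $y_k,y'_k\in\R$ by
\[
y_0=y'_0=0,\qquad y_{k+1}-y_k=\ell_k,\qquad y'_{k+1}-y'_k=\ell_k^{-1}.
\]
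There are affine maps $h,h'$ with $h(y_k)=y_{k+4}$ and $h'(y'_k)=y'_{k+4}$ for all $k$. The multiplier of $h$ is $e^{2q}$.

For $j<k$, let $g_{j,k}$ be the affine map sending $y_j$ to $y'_j$ and $y_k$ to $y'_k$. Then $g_{j+4,k+4}=h'g_{j,k}h^{-1}$, and the multiplier of $g_{j,k}$ is
\[
m_{j,k}=\frac{\ell_j^{-1}+\dots+\ell_{k-1}^{-1}}{\ell_j+\dots+\ell_{k-1}} .
\]
Since $\ell_{k-1-i}\,\ell_{k+i}=\ell_{k-1}\ell_k$ for every $i$, we have the exact identity
\begin{equation}\label{eq:key}
m_{k-3,k}\,m_{k,k+3}=(\ell_{k-1}\ell_k)^{-2}=m_{k-1,k}\,m_{k,k+1}.
\end{equation}
We also have
\begin{equation}\label{eq:log}
\log m_{j,k}=-\frac2{k-j}\sum_{i=j}^{k-1}\log\ell_i+O(t^2).
\end{equation}

\smallskip
\emph{A flat bundle over two columns.} We work in the complement of the rods, which is homotopy equivalent to $W$. The horizontal rods at heights $0,1,2,3$ project to the circles $z=1$, $x=0$, $z=3$, $x=2$ in the $(x,z)$-torus. These circles cut it into four squares. By a \emph{column} we mean the product of a closed square with the $y$-circle, with the rods removed. Each of its four walls has one horizontal slit.

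The columns $E$ over $[0,2]\times[1,3]$ and $E'$ over $[2,4]\times[-1,1]$ contain no vertical rod. They meet only along the four vertical circles over the corners. From these circles the following heights are removed modulo $4$:
\[
\begin{array}{c|cccc}
(x,z)&(0,1)&(0,3)&(2,3)&(2,1)\\ \hline
\text{heights}&0,1&1,2&2,3&3,4
\end{array}
\]
Unwrap the $y$-circle. The two columns become contractible, and they meet along vertical segments of the form $(k,k+1)$ or $(k+1,k+4)$. Take the trivial $\R$-bundle over each of them, and let the deck transformation $y\mapsto y+4$ act on the fibres by $h$ and $h'$ respectively. Over a segment $(j,k)$, identify the fibre of the first bundle with that of the second by $g_{j,k}$. This defines a flat $\Aff^+(\R)$-bundle over $E\cup E'$.

A loop which leaves $E$ through a segment $(j,k)$ and returns through $(j',k')$ has holonomy $g_{j,k}^{-1}g_{j',k'}$. If the loop climbs once around the $y$-circle, this is multiplied on the right by $h$.

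\smallskip
\emph{Extension over the other columns.} Each of the two remaining columns contains one vertical rod and has fundamental group $\Z^2$. It meets $E\cup E'$ in its outer torus with four disjoint slits removed. The fundamental group of this slit torus surjects onto that of the column, and the kernel is normally generated by the loops around the slits. By van Kampen's theorem, the flat bundle extends provided these loops have trivial holonomy.

Consider a slit at height $k$ in a wall of $E$. The loop around it crosses the segments $(k,k+1)$ and $(k-3,k)$ at one end of the slit, and $(k-1,k)$ and $(k,k+3)$ at the other. Up to conjugation and inversion, its holonomy is
\[
g_{k,k+1}^{-1}\,g_{k-3,k}\,g_{k-1,k}^{-1}\,g_{k,k+3}.
\]
This map fixes $y_k$ and has multiplier $1$ by \eqref{eq:key}, so it is the identity. For a wall of $E'$ the same argument applies with each $g_{j,k}$ replaced by its inverse.

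We obtain $\rho_t$, depending smoothly on $t$. At $t=0$ all the $g_{j,k}$ are the identity and $h=h'$ is the translation by $4$. So $\rho_0$ is the holonomy of the height function.

\smallskip
\emph{The longitudes.} The longitude of a horizontal rod runs just above it, first in a wall of $E$ and then in a wall of $E'$. The table of heights gives the following holonomies:
\[
R_1^0:\ g_{0,3}^{-1}g_{0,1},\qquad R_1^1:\ g_{2,3}^{-1}g_{2,5},\qquad
R_3^0:\ g_{1,2}^{-1}g_{1,4},\qquad R_3^1:\ g_{3,6}^{-1}g_{3,4}.
\]
They fix $y_0,y_2,y_1,y_3$ respectively, and $y_k=k$ at $t=0$. Passing to another lift conjugates by some $\rho_t(\gamma)$, which is continuous in $t$. This proves (2).

By \eqref{eq:log}, up to $O(t^2)$,
\[
\log\frac{m_{0,1}}{m_{0,3}}=\frac{2(p+q)}3=t\alpha,\qquad
\log\frac{m_{1,4}}{m_{1,2}}=\frac{2p-4q}3=t\beta .
\]
Since $m_{j+2,k+2}=e^{-2q}m_{j,k}$, the multipliers for $R_1^1$ and $R_3^1$ are the inverses of those for $R_1^0$ and $R_3^0$.

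The rod $R_2^0$ lies in the column over $[0,2]\times[-1,1]$. Two walls of this column meet at the corner $(0,1)$: a wall of $E$ slit at height $0$, and a wall of $E'$ slit at height $1$. The longitude is homotopic to the loop that climbs the first wall from height $\frac12$ to height $2$, crosses to the second, climbs to height $4+\frac12$, and crosses back. Its holonomy is $g_{1,4}^{-1}g_{4,5}h$. Up to $O(t^2)$, the logarithm of its multiplier is
\[
\frac{4(p+q)}3-4q+2q=\frac{4p-2q}3=t(\alpha+\beta).
\]
The rod $R_2^1$ lies in the column over $[2,4]\times[1,3]$, where the roles of $E$ and $E'$ at the same corner are exchanged. This replaces $(p,q)$ by $(-p,-q)$, and completes the proof of (1).
\end{proof}

\section{Destabilization of bundles and doubling of affine manifolds}

The first lemma is standard.

\begin{lem}\label{lem:destab}
Let $X$ be a closed oriented manifold of even dimension $n$. Two stably isomorphic oriented $\R^n$-bundles over $X$ with the same Euler number are isomorphic.
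\end{lem}

\begin{proof}
The map $BSO(n+1)\to BSO$ is $(n+1)$-connected, so the bundles become isomorphic after adding one trivial line. Using a reflection in that line, we can make the isomorphism preserve orientation. The two bundles are therefore the orthogonal complements of two unit sections of one oriented $\R^{n+1}$-bundle.

The only obstruction to a homotopy between these sections is their difference class $\delta\in H^n(X;\Z)\cong\Z$. The Euler numbers of the complements differ by $\pm\chi(S^n)\,\delta=\pm2\delta$. Hence $\delta=0$.
\end{proof}

\begin{lem}\label{lem:mirror}
Let $W$ be a compact manifold with boundary, and let $D:\widetilde W\to\R^n$ be a local diffeomorphism, equivariant for an affine holonomy representation. Suppose that for each component $T$ of $\partial W$ there are a lift $\widetilde T$ and affine coordinates $(s,w)\in\R\times\R^{n-1}$ such that:
\begin{itemize}
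\item the holonomy of the stabilizer of $\widetilde T$ commutes with the reflection $\sigma(s,w)=(-s,w)$;
\item $s\circ D<0$ on $\widetilde T$;
\item $D^*\partial_s$ points strictly out of $\widetilde W$ along $\widetilde T$.
\end{itemize}
Then the affine structure extends to the double of $W$. Its holonomy lies in the group generated by the holonomy of $W$ and the reflections $\sigma$.
\end{lem}

\begin{proof}
Write $D(u)=(s(u),w(u))$, and define a map on $\widetilde T\times[0,1]$ by
\[
F(u,\tau)=(1-\tau)D(u)+\tau\,\sigma D(u)=\big((1-2\tau)s(u),\,w(u)\big).
\]
By the first hypothesis, $F$ is equivariant. By the third, $w$ restricts to a local diffeomorphism on $\widetilde T$. By the second, $\partial_\tau F$ is a positive multiple of $\partial_s$. So $F$ is a local diffeomorphism and defines an affine structure on $T\times[0,1]$.

At $\tau=0$ the maps $F$ and $D$ agree, and by the third hypothesis their local images lie on opposite sides of the immersed hypersurface $D(\widetilde T)$. They therefore combine to give affine charts across $T\times\{0\}$. Since $F(u,1-\tau)=\sigma F(u,\tau)$, the same holds at $\tau=1$ for a second copy of $W$, developed by $\sigma\circ D$.

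Doing this for every $T$ gives an affine structure on $W\cup(\partial W\times[0,1])\cup W$, which is the double of $W$. Along $T$ the two copies are related by $\sigma$, which gives the statement about the holonomy.
\end{proof}

\end{document}
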